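\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\dg}{^\circ}

\title[Scattering for three equal masses]{Hyperbolic solutions for the planar three-body problem with equal masses: scattering and dense beams}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For the planar three-body problem with equal masses
$$
\ddot x_j=-\sum_{k\neq j}\frac{x_j-x_k}{|x_j-x_k|^3},\qquad j=1,2,3,
$$
we construct entire collision-free solutions with prescribed limit velocities at both ends of time. If the incoming velocities are collinear, or form an equilateral or nearly equilateral triangle, almost every outcome allowed by the conservation of energy and linear momentum occurs. For these beams, this answers positively Montgomery's question on the density of the scattered image. For an arbitrary beam, the same holds outside an explicit set of outcomes, all of which reverse the orientation of the triangle.
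\end{abstract}

\maketitle

\section{Introduction and statement of the main results}

A solution of the $N$-body problem is \emph{hyperbolic}, in the past or in the future, if the bodies have pairwise distinct limit velocities. The scattering problem asks which outgoing velocities can follow given incoming ones. For two bodies, Kepler's hyperbolas reach all outgoing directions but two. For $N\geq3$, no obstruction is apparent beyond the conservation of energy and linear momentum, and the last of the four open questions in Montgomery's book \cite{Mon} reads: \emph{does a scattered beam have a dense image?}

We consider three unit masses in the plane, that is, the equation
\begin{equation}\label{eqmain}
\ddot x=\nabla U(x),\qquad U(x)=\sum_{j=1}^3\frac1{r_j(x)},\qquad r_j(x)=|x_{j+1}-x_{j+2}|,
\end{equation}
on the Euclidean space $X=\{x\in\C^3: x_1+x_2+x_3=0\}$; indices are taken modulo $3$. By scaling, we can fix the positive energy level
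\begin{equation}\label{energy}
|\dot x|^2=1+2U(x).
\end{equation}
The limit velocities then belong to $\Sp^*=\Sp\setminus(\Delta_1\cup\Delta_2\cup\Delta_3)$, where $\Sp$ is the unit sphere of $X$ and $\Delta_j=\{r_j=0\}$. The \emph{beam} of $a\in\Sp^*$ is the family of solutions with $\dot x(-\infty)=a$. Its \emph{image} $\mathcal I(a)$ is the set of all $b\in\Sp^*$ for which \eqref{eqmain} has a collision-free solution $x:\R\to X$ with
$$
\lim_{t\to-\infty}\dot x(t)=a,\qquad \lim_{t\to+\infty}\dot x(t)=b.
$$
We regard $a$ and $b$ as labelled triangles. Our main result is the following.

\begin{theorem}\label{thmain}
Let $a\in\Sp^*$ be either collinear, or such that
\begin{equation}\label{neareq}
\max_j r_j(a)\leq 1.05\,\min_j r_j(a).
\end{equation}
Then $\mathcal I(a)$ has full measure in $\Sp$. In particular, it is dense.
\end{theorem}

To deal with an arbitrary beam, we introduce the nine conditions
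\begin{equation}\tag{$T_{ij}$}
|a_i-b_j|>r_i(a)+r_j(b).
\end{equation}
We denote by $\mathcal E(a)$ the set of all $b\in\Sp$ such that $a$ and $b$ are non-collinear with opposite orientations and, for some $j\neq k$, condition $(T_{jj})$ holds together with $(T_{jk})$ or $(T_{kj})$.

\begin{theorem}\label{thall}
For every $a\in\Sp^*$, almost every $b\in\Sp\setminus\mathcal E(a)$ belongs to $\mathcal I(a)$.
\end{theorem}

We stress that in both statements the bodies keep their labels, and that $b$ itself is prescribed, not only its shape. The results do not cover the whole of Montgomery's question: we assume equal masses and, for beams other than those of Theorem \ref{thmain}, we do not know what happens in $\mathcal E(a)$; see Remark \ref{remgap}.

The study of hyperbolic solutions goes back to Chazy \cite{Cha}. Duignan, Moeckel, Montgomery and Yu \cite{DMMY} proved, by means of weakly interacting solutions, that the image of a generic beam has non-empty interior. Maderna and Venturelli \cite{MV} prescribed the limit velocity at one end, together with an initial configuration. They also asked how large the image of a beam is, singling out the case of three equal masses with an equilateral past. More recently, Moeckel \cite{Moe} studied scattering in the isosceles subproblem, and Lie and Yu \cite{LY} solved the planar problem for the potentials $r^{-\alpha}$ with $\alpha\geq2$. The latter authors minimize in homotopy classes whose paths all have angular length larger than $\pi$, a condition which we use as well. For such potentials, however, paths of finite action have no collisions, while for the Newtonian one collisions are the main difficulty.

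Our solutions are limits of topologically constrained minimizers whose endpoints go to infinity. For the $N$-centre problem, this kind of approximation was carried out in \cite{BDT,BDP}, and constraints modulo $2$ were combined with Levi-Civita regularization in \cite{ST,BDP}. We work in a sixteen-fold branched covering of $X$, which induces Lema\^{\i}tre's octahedral map on shapes (see \cite{MM}), so that there are sixteen classes to choose from. A class can fail in two ways: its minimizers can drift to infinity, or they can fall into triple collision. The first failure is governed by a point billiard in the sense of \cite{FKM}, and we show that it affects at most ten classes, apart from one special situation. The second is governed by the zero-energy problem, as in \cite{BTV}, and we show that at least eleven classes are free from it.

The last count uses three explicit test paths on the shape sphere, in the spirit of \cite{CM}. Their estimate is reduced to finitely many inequalities between elementary functions, listed in Tables \ref{tab1}--\ref{tab3}, each of which can be checked with a pocket calculator.

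\subsection{Plan of the paper}
Section \ref{sez2} deals with the fixed-endpoints problem in the covering. In Section \ref{sez3} we choose the class, and in Section \ref{sez4} we construct the entire solutions. We use the following known facts.
\begin{itemize}
\item[(F1)] (\cite{Cha}, \cite[Sections 3 and 4]{DMMY}.) Hyperbolicity, in the past or in the future, is an open condition, and the limit velocity depends analytically on the initial data. Modulo time translations, the beam of $a$ is an analytic manifold of dimension $3$. After a time shift, the difference of two of its solutions converges, as $t\to-\infty$, to a vector orthogonal to $a$.
\item[(F2)] (\cite{MV}.) For every $A\in\Sp^*$ there is a \emph{minimal ray} $\gamma:[0,+\infty)\to X$ with $\gamma(0)=0$ and $\dot\gamma(+\infty)=A$. This is a collision-free solution for $t>0$, whose arcs minimize $\int\sqrt{1+2U}\,|dx|$ with fixed endpoints.
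\item[(F3)] (Sundman; see \cite{Win}.) A solution with a triple collision at $t=0$ has zero angular momentum. Its shape tends to that of a central configuration, and its size is asymptotic to that of the corresponding zero-energy homothetic solution.
\end{itemize}

\section{Minimizers of the Bolza problem}\label{sez2}

\subsection{The shape sphere and the covering}
Let $\omega=e^{2\pi i/3}$ and write $x_j=(\omega^{-j}\zeta+\omega^j\eta)/\sqrt3$, so that $|x|^2=|\zeta|^2+|\eta|^2$. The \emph{shape} of $x\neq0$ is the point of the unit two-sphere with longitude $\lambda$ and latitude $\beta$ given by $\eta/\zeta=\tan(45\dg-\beta/2)e^{i\lambda}$. On $\Sp$ we have
\begin{equation}\label{sides}
r_j^2=1-\cos\beta\cos(\lambda-120\dg j),\qquad r_j^2+3|x_j|^2=2 .
\end{equation}
The poles are the equilateral shapes, the equator consists of the collinear ones, and the hemispheres correspond to the two orientations. The three collision points cut the equator into arcs $E_1,E_2,E_3$, with midpoints (the Euler shapes) at longitudes $-60\dg$, $60\dg$, $180\dg$.

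We set $u=U/3$ on $\Sp$. For fixed $\lambda$, this is a convex function of $\cos\beta$, with zero derivative at the poles. Hence $u$ is non-increasing in $|\beta|$, and $u\geq1$.

A path in $\Sp$ is \emph{horizontal} if its angular momentum vanishes. Its length is then half of the length of its shape, and
\begin{equation}\label{horiz}
d\arg\zeta=-\tfrac12(1-\sin\beta)\,d\lambda,\qquad d\arg\eta=\tfrac12(1+\sin\beta)\,d\lambda .
\end{equation}

We define $\Pi:\widetilde X=\C^2\to X$ by prescribing the sides $q_j=x_{j+1}-x_{j+2}$:
$$
q_1=(z_1^2-z_2^2)^2,\qquad q_2=-(z_1^2+z_2^2)^2,\qquad q_3=4z_1^2z_2^2 .
$$
The fibres of $\Pi$ are the orbits of the group $G$ of order $16$ generated by the multiplication by $i$, the exchange of $z_1$ and $z_2$, and $\mathrm{diag}(1,-1)$. Outside the collisions, $\Pi$ is a covering. Near a point over $\Delta_j\setminus\{0\}$, the functions $\sqrt{q_j}$ and $x_j$ are local coordinates. The space $\widetilde X\setminus\{0\}$ is the universal covering of the set of non-zero triples $(\sqrt{q_1},\sqrt{q_2},\sqrt{q_3})$, so that relabellings and reflections lift to $\widetilde X$.

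On the Riemann sphere of the variable $z_1/z_2$, the preimages of $E_1,E_2,E_3$ are the imaginary axis, the real axis and the unit circle. They bound eight octants, each of which is mapped homeomorphically onto a hemisphere. We call \emph{cells} the corresponding closed regions of $\widetilde X\setminus\{0\}$. The sixteen lifts of a non-collinear configuration lie in four cells, four in each. Once a base cell is chosen, we label the cells by the subsets of $\{1,2,3\}$: the base cell has label $\emptyset$, and crossing $E_j$ adds or removes $j$.

Norms and lengths in $\widetilde X$ are always those of the projections. We denote by $d$ and $d_0$ the distances on $\widetilde X$ associated with the lengths
$$
L=\int\sqrt{1+2U}\,|dx|,\qquad L_0=\int\sqrt{2U}\,|dx|,
$$
and by $\angle$ the distance on $\Pi^{-1}(\Sp)$ associated with the Euclidean length. Since $\sqrt U$ is integrable across the collisions, $d$ is finite and $d(P,0)\to0$ as $P\to0$. By developing a path in a plane, we also have the following elementary fact:
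\begin{equation}\label{cone}
\parbox{0.85\textwidth}{a path of Euclidean length at most $2$ between points of norm $1$ either consists of two radii, or avoids $0$ and has a radial projection of length less than $\pi$.}
\end{equation}

\subsection{Regularity of minimizers}
A \emph{minimizer} is a path in $\widetilde X$ whose compact arcs realize the distance $d$. Any two points are joined by a minimizer, by Ascoli's theorem and the lower semicontinuity of $L$.

\begin{lemma}\label{lemreg}
A minimizer which avoids $0$, parametrized according to \eqref{energy}, projects to a solution of \eqref{eqmain} with isolated binary collisions. Through these, it solves the analytic Levi-Civita equations. In particular, it is determined by any of its arcs.
\end{lemma}

\begin{proof}
The collision times form a closed null set, $U$ is locally integrable in time, and the path minimizes the action $\int(\frac12|\dot x|^2+U+\frac12)\,dt$. So it solves \eqref{eqmain} outside the collisions.

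Near a collision at time $0$, use the Jacobi coordinates $\xi=q_j/\sqrt2$ and $y=\sqrt{3/2}\,x_j$, in which $U=\mu/|\xi|+W$ with $\mu=1/\sqrt2$ and $W$ analytic. Variations of $y$ give $\ddot y=\nabla_yW$ on a full neighbourhood of $0$. Hence
$$
H:=\tfrac12|\dot\xi|^2-\mu/|\xi|=\tfrac12+W-\tfrac12|\dot y|^2
$$
extends continuously. The second derivative of $|\xi|^2$ equals $4H+2\mu/|\xi|+O(|\xi|)>0$ outside the collisions, so the collision is isolated.

With $\xi=z^2$ and $dt=|z|^2d\tau$ we find, on each side of $\tau=0$,
$$
2z''=Hz+|z|^2\bar z\,\nabla_\xi W,\qquad 2|z'|^2=\mu+H|z|^2 .
$$
Thus the limits $z'(0^\pm)$ exist and have the same non-zero modulus. Suppose that they differ. On $[-\tau,\tau]$, first move $y$ to its final value keeping $z=z(-\tau)$; this costs $O(\tau^2)$, since $y$ varies by $O(\tau^3)$. Then move $z$ along the chord. For fixed $y$ the length element is $\sqrt{8\mu}\,(1+O(|z|^2))|dz|$, so we gain an amount of order $\tau$, a contradiction. Hence $(z,z',y,\dot y)$ is continuous and solves an analytic system across $\tau=0$.
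\end{proof}

\subsection{Minimal rays}

\begin{lemma}\label{lemray}
Let $\gamma$ be a minimal ray with limit velocity $A\in\Sp^*$, and let $\beta_A$ be the latitude of $A$. The shape of $\gamma$ stays in a closed hemisphere, and $\gamma/|\gamma|$ converges, as $t\to0$, to an equilateral configuration $c$. Moreover:
\begin{itemize}
\item[(i)] if $r_j(A)^2<1/2$, then $|\arg(A_j/c_j)|\leq30\dg$;
\item[(ii)] if $\cos\beta_A\leq0.069$, then $|\arg(A_j/c_j)|<2.1\dg$ for every $j$.
\end{itemize}
\end{lemma}

\begin{proof}
The equator and the meridians $\lambda\in60\dg\mathbb Z$ are mirrors of symmetries of $u$, and cut the sphere into twelve triangles. Fix $T>0$. On $(0,T]$, fold the shape of $\gamma$ by reflections into a triangle containing the shape of $\gamma(T)$, and then replace $|\beta(t)|$ with $\max_{[t,T]}|\beta|$. Keep the size $|\gamma(t)|$, and take the path with zero angular momentum ending at $\gamma(T)$. These operations do not increase the length. Followed by $\gamma|_{[T,T+1]}$, the new path is therefore minimizing, and it coincides with $\gamma$ by uniqueness for the Cauchy problem. As $T$ is arbitrary, the shape stays in one triangle and $|\beta|$ is non-increasing in $t$.

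By (F3), either the shape tends to a pole, or $\gamma$ is collinear and tends to an Euler shape. We exclude the second case by the Hardy inequality argument of \cite{BS}. We can assume that $\gamma$ is real, with the body $2$ in the middle; then $r_1^3\sim r_3^3\sim\frac{45}{8}t^2$. The second variation of the action in the direction $i\varphi(t)(1,-2,1)/\sqrt6$ is
$$
\int\Big(\dot\varphi^2-\big(\tfrac8{15}+o(1)\big)\frac{\varphi^2}{t^2}\Big)\,dt .
$$
Since $\frac8{15}>\frac14$, this is negative for a suitable $\varphi$ with compact support near $t=0$, against minimality.

By symmetry, assume that the triangle is $\{\beta\geq0,\ 0\leq\lambda\leq60\dg\}$. The function $f=\frac12(1-\sin\beta)$ is non-decreasing, from $0$ to $f_A\leq\frac12$. Integrating \eqref{horiz} by parts, we see that $\arg\zeta$ converges as $t\to0$. Its total increment is $f_A(\bar\lambda-\lambda_A)$ for some $\bar\lambda\in[0,60\dg]$. If $w$ is the value of $\eta/\zeta$ at $A$, we get
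$$
\arg(A_j/c_j)=f_A(\bar\lambda-\lambda_A)+\arg(1+\omega^{-j}w).
$$
In case (i), \eqref{sides} forces $j=3$, and we conclude from $0\leq\arg(1+w)\leq\lambda_A/2$. In case (ii), we conclude from $|w|\leq0.0346$ and $f_A\leq0.0012$.
\end{proof}

\section{The choice of the class}\label{sez3}

Let $a,b\in\Sp^*$, with $b$ non-collinear. The bodies have to come from the direction $A=-a$ and to leave in the direction $B=b$. Take minimal rays $\gamma^-,\gamma^+$ with limit velocities $A,B$, and let $c^-,c^+$ be the equilateral configurations given by Lemma \ref{lemray}. If $A$ is collinear, we reflect $\gamma^-$ in the line of $A$ when necessary, so that $c^-$ and $c^+$ have the same orientation. By symmetry, we assume that the shape of $c^-$ is the north pole.

Fix a lift $\tilde c^-$ of $c^-$, and take its cell as the base cell. This determines lifts of $\gamma^-$ and of $A$; we call the latter $\tilde A$. In the same way, the lifts of $\gamma^+$ match each lift $\tilde B$ of $B$ with a lift $\tilde c^+$ of $c^+$ in the same cell. We say that
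\begin{itemize}
\item $\tilde B$ is \emph{near} if $\angle(\tilde A,\tilde B)<\pi$;
\item $\tilde B$, or $\tilde c^+$, is \emph{linked} if $d_0(\tilde c^-,\tilde c^+)<4\sqrt6$.
\end{itemize}
Here $4\sqrt6$ is the $L_0$-length of the radial path through the triple collision. We look for a lift which is linked but not near.

\subsection{Counting the near lifts}

\begin{proposition}\label{propnear}
There are at most $12$ near lifts. If there are more than $10$, then, for some ordering $j,k,l$ of the indices, $(T_{jj})$ holds and there are two cells, whose labels have symmetric difference $\{k,l\}$, which contain four near lifts each. If there are $12$, then $(T_{jm})$ or $(T_{mj})$ also holds for some $m\neq j$.
\end{proposition}

\begin{proof}
Consider the words $j_1\dots j_n$, $n\geq0$, in the letters $1,2,3$, with no two consecutive letters equal. We call a word \emph{short} if the convex function
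$$
F(y_1,\dots,y_n)=|y_1-A|+|y_2-y_1|+\dots+|B-y_n|,\qquad y_m\in\Delta_{j_m},
$$
takes a value less than $2$.

\emph{Step 1: there are at most as many near lifts as short words.} A near lift is joined to $\tilde A$ by a path of least Euclidean length. This length is less than $2$, so the path avoids $0$. Its projection is straight outside the planes $\Delta_j$, and passes from one plane to another only finitely many times. A segment with both ends in $\Delta_j$ lies in $\Delta_j$. Hence the projection is a polygon, and we take as vertices its contacts with the planes. By sliding a vertex in $\Delta_j$, we see that the unit directions of the adjacent sides have the same projection on $\Delta_j$. In particular, since $A$ is collision-free, no side lies in a plane.

At each vertex, a lift can be continued in two ways. If the polygon bends there, a small chord cutting the corner can be lifted, and shortens one of the two continuations. So a polygon with $m$ straight vertices accounts for at most $2^m$ near lifts. On the other hand, deleting any subset of these $m$ vertices gives a short word, together with a critical point of its function $F$.

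It remains to see that each word arises only once; this is the convexity argument of \cite{FKM}. Two such critical points both minimize $F$. By the equality case of the triangle inequality, their corresponding sides have the same directions. These directions determine $y_1,y_2,\dots$ successively.

\emph{Step 2: restrictions on short words.} Unit vectors in different planes $\Delta_j$ make an angle of at least $60\dg$. By \eqref{cone}, a short word has at most three letters. Moreover, if $ikj$ is short, the angles between $A$ and $\Delta_i$ and between $B$ and $\Delta_j$ have sum less than $60\dg$. Two short three-letter words therefore cannot differ both in the first and in the last letter. It follows that they all share the first letter, or they all share the last one.

Suppose that $a=p^0,p^1,\dots,p^n=b$ lie in the closed unit ball of $X$, and that $p^m-p^{m-1}$ has vanishing $j_m$-th component, that is, it is orthogonal to $\Delta_{j_m}$. Then the word is not short, because, with $y_0=A$ and $y_{n+1}=B$,
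$$
F\geq\sum_{m=0}^n p^m\cdot(y_{m+1}-y_m)=b\cdot B-a\cdot A=2 .
$$
Set $Q(y,y')=|y|^2+|y'|^2+y\cdot y'$ for $y,y'\in\C$, so that $|p|^2=2Q(p_i,p_j)$ for $p\in X$ and $i\neq j$. We deduce that
\begin{equation}\label{two}
ij\text{ short}\quad\Longrightarrow\quad Q(a_i,b_j)>\tfrac12 .
\end{equation}
For the word $ikj$, the points $p^1,p^2$ are determined by their common $k$-th component $y$. They lie in the unit ball if $|y+a_i/2|\leq r_i(a)/2$ and $|y+b_j/2|\leq r_j(b)/2$. Hence, if $ikj$ is short, these two discs are disjoint, which is $(T_{ij})$.

In this case, let $l\notin\{i,k\}$ and $m\notin\{j,k\}$, and set $\xi=(a_k-a_l)/2$, $\xi'=(b_m-b_k)/2$. Condition $(T_{ij})$ gives $|\xi+\xi'|<|a_i-b_j|/2$. Therefore, by \eqref{sides},
\begin{align*}
Q(a_k,b_m)+Q(a_l,b_k)&=\tfrac12Q(a_i,b_j)+|\xi|^2+|\xi'|^2+|\xi+\xi'|^2\\
&<\tfrac34|a_i|^2+|\xi|^2+\tfrac34|b_j|^2+|\xi'|^2=1 .
\end{align*}
By \eqref{two}, the words $km$ and $lk$ are not both short.

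\emph{Step 3: the count.} There are ten words with at most two letters. Up to exchanging $A$ and $B$, the short three-letter words are among $jkl$, $jlk$, $jkj$, $jlj$, for some ordering $j,k,l$ of the indices. By Step 2, the first excludes one of $kj,lk$, and the second excludes one of $lj,kl$. So there are at most $12$ short words, and at most $10$ unless $jkj$ or $jlj$ is short. In the latter case $(T_{jj})$ holds, and one of $kl,lk$ is excluded. Then the number $12$ can be reached only if $jkl$ or $jlk$ is short, which gives the last assertion.

\emph{Step 4: two full cells.} Suppose, to fix the notation, that $3k3$ is short, and lift from $\tilde A$ a polygon of length less than $2$ with vertices $y_1,y_2,y_3$. The set $\Pi^{-1}(\Delta_3)$ is the union of the two coordinate axes; say that $\tilde y_1\in\{z_2=0\}$. The non-trivial element of $G$ fixing $\tilde y_2$ exchanges the axes, so we can choose the lift with $\tilde y_3\in\{z_1=0\}$.

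The map $\mathrm{diag}(1,i)$ covers the exchange of the bodies $1$ and $2$, so it preserves lengths, and it fixes $\tilde y_1$. Hence the four points $i^n\tilde y_3$ have the same Euclidean distance from $\tilde y_1$. Applying the eight diagonal elements of $G$ to the last side, we obtain eight near lifts. They fill two cells exchanged by $\mathrm{diag}(1,-1)$, whose labels differ by $\{1,2\}$.
\end{proof}

\subsection{Test paths at zero energy}
We call a path in $\Sp$ \emph{admissible} if it starts at an equilateral configuration and, with $s$ its arc length, the equation
\begin{equation}\label{odev}
\frac{dv}{ds}=\frac12\sqrt{u-v^2}
\end{equation}
has a solution with values in $(-1,0]$ along the whole path. (Up to a factor, $v$ is McGehee's radial velocity \cite{McG}.) We allow the path to cross a binary collision, where $\sqrt u$ is integrable.

\begin{lemma}\label{lemadm}
Suppose that $\tilde c^-$ is joined to $\tilde c^+$ by a lift of a path which consists of an admissible path, followed by a second one run backwards, and that the two have the same function $u(s)$. Then $\tilde c^+$ is linked.
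\end{lemma}

\begin{proof}
Multiply each half by $\varrho^2$, where $\varrho(0)=1$ and $\varrho'/\varrho=v/(2\sqrt{u-v^2})$. Its $L_0$-length becomes
$$
2\sqrt6\int\sqrt u\,\sqrt{\varrho'^2+\varrho^2/4}\,ds=2\sqrt6\int(\varrho v)'\,ds\leq-2\sqrt6\,v(0)<2\sqrt6 ,
$$
as required.
\end{proof}

Our paths are made of \emph{steps}. A step is obtained from a horizontal path of length $s$ whose shape is a shortest great circle arc, by superimposing a uniform rotation of the plane through a total angle $\theta$. Its length is $\ell=\sqrt{s^2+\theta^2}$, with angles in radians. If the shapes of the endpoints are $(\lambda,\beta)$ and $(\lambda',\beta')$, with sides $r_j$ and $r_j'$ given by \eqref{sides}, then
\begin{equation}\label{eqs}
\cos2s=\sin\beta\sin\beta'+\cos\beta\cos\beta'\cos(\lambda'-\lambda).
\end{equation}
We set
\begin{equation}\label{eqM}
\begin{gathered}
e_j^2=(1-\cos s)\Big(2+\frac{2-r_j^2-r_j'^2}{\cos s}\Big),\\
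M=\frac{2\sin(s/2)}{3s}\sum_{j=1}^3\frac1{e_j}\log\frac{r_j+r_j'+e_j}{r_j+r_j'-e_j}.
\end{gathered}
\end{equation}

\begin{lemma}\label{lemstep}
Let $-1<v_0<v_1\leq0$.
\begin{itemize}
\item[(i)] On a step from a pole to $|\beta|=70\dg$, equation \eqref{odev} has a solution with values in $(-1,v_1]$, provided that
\begin{equation}\label{first}
4\arccos^2(-v_1)>\ell^2\Big(1+\frac{0.0282}{1-v_1^2}\Big).
\end{equation}
\item[(ii)] On a collision-free step, a solution starting in $(-1,v_0]$ stays in $(-1,v_1]$, provided that
\begin{equation}\label{step}
M\leq\frac{4(v_1-v_0)^2}{\ell^2}+\Big(\frac{v_0+v_1}2\Big)^2\Big(1-\frac{\ell^2}{48}\Big).
\end{equation}
\item[(iii)] Consider a horizontal path which follows a meridian from $|\beta|=10\dg$ to a binary collision, and then to $|\beta|=10\dg$ again. A solution starting in $(-1,-0.7483]$ stays in $(-1,-0.454]$.
\end{itemize}
\end{lemma}

\begin{proof}
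(i) Expand $u$ in powers of $\cos\beta$. The linear term vanishes, and each coefficient is a cosine polynomial in $\lambda$ with non-negative coefficients. Hence $(u-1)/\cos^2\beta$ is at most its value at $(\lambda,\beta)=(0,70\dg)$, which is less than $0.231$. If $t\in[0,1]$ parametrizes the step uniformly, we get $u-1\leq0.0282\,t^2$.

With $v=-\cos\chi$, equation \eqref{odev} reads $4(d\chi/dt)^2=\ell^2(1+(u-1)/\sin^2\chi)$. Let $\chi_1=\arccos(-v_1)$. Since $\sin(\chi_1t)\geq t\sin\chi_1$, the function $\varepsilon+(\chi_1-\varepsilon)t$ is a supersolution for small $\varepsilon>0$.

(ii) We first show that the mean of $u$ on the step is at most $M$. We can take $\theta=0$, so that the step is a great circle arc from $x$ to $x'$ in $\Sp$. Along this circle, $r_j^2-1$ is a linear combination of $\cos2t$ and $\sin2t$, where $t$ is the arc length from the midpoint. Since $x'-x$ is $2\sin(s/2)$ times the point $t=\pi/2$, we find $|q_j(x')-q_j(x)|=e_j$. The formula for the potential of a segment now shows that the integral of $U$ along the chord $[x,x']$ is $3sM$. By radial projection, the same integral equals $3\int u(t)\,dt/\cos t\geq3\int u\,dt$.

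By comparison, we can assume that $v$ starts at $v_0$. If it reaches $v_1$ before the end of the step, extend it as a constant. Since $4v'^2+v^2=u$ before that time, and $v_1^2<1\leq u$, we get $\int(4v'^2+v^2)\,ds<\ell M$. But the minimum of this integral, with boundary values $v_0$ and $v_1$, is
$$
(v_1-v_0)^2\coth(\ell/4)+(v_0+v_1)^2\tanh(\ell/4).
$$
As $\coth t\geq1/t$ and $\tanh t\geq t-t^3/3$, this contradicts \eqref{step}.

(iii) At distance $s\leq\pi/36$ from the collision, \eqref{sides} gives $u\leq0.2361/s+0.546$. As long as $v^2\geq0.2$, the total increase of $v$ is at most
$$
\int_0^{\pi/36}\Big(\frac{0.2361}s+0.346\Big)^{1/2}ds\leq\int_0^{\pi/36}\Big(\sqrt{\frac{0.2361}s}+0.173\sqrt{\frac s{0.2361}}\Big)ds ,
$$
which is less than $0.294$.
\end{proof}

Tables \ref{tab1}--\ref{tab3} describe three paths starting at the north pole. Each row is a step. It gives the final shape $(\lambda,\beta)$ and the rotation $\theta$, in degrees, upper bounds for $\ell^2$ and $M$ computed from \eqref{eqs} and \eqref{eqM}, and a number $v$. The column $\varphi$ will be used in the next subsection.

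In each table, the first row satisfies \eqref{first}. Every other row satisfies \eqref{step}, with $v_0$ taken from the previous row, except for the passage through the collision in Table \ref{tab1}, which is covered by Lemma \ref{lemstep}(iii). For example, in the second row of Table \ref{tab2} the right-hand side of \eqref{step} exceeds $1.038$, while $M\leq1.037$.

\begin{table}[ht]
\caption{Path I. The sum of the angles $\theta$ is $60\dg$.}\label{tab1}
\begin{tabular}{rrr|rrr}
$\lambda$&$\beta$&$\theta$&$\ell^2\leq$&$M\leq$&$v$\\ \hline
0&70&19&0.14043&&$-0.9731$\\
0&60&5&0.01524&1.046&$-0.9516$\\
0&50&4&0.01249&1.101&$-0.9253$\\
0&35&5&0.02476&1.229&$-0.8742$\\
0&20&3&0.01988&1.574&$-0.8085$\\
0&10&1&0.00793&2.426&$-0.7483$\\
0&10&0&\multicolumn{2}{c}{via the collision}&$-0.4540$\\
0&20&2&0.00884&2.426&$-0.3833$\\
0&35&3&0.01988&1.574&$-0.2980$\\
0&50&4&0.02201&1.229&$-0.2178$\\
0&90&14&0.18156&1.047&$0$
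\end{tabular}
\end{table}

\begin{table}[ht]
\caption{Path II. The sum of the angles $\theta$ is $17\dg$.}\label{tab2}
\begin{tabular}{rrr|rrr|r}
$\lambda$&$\beta$&$\theta$&$\ell^2\leq$&$M\leq$&$v$&$\varphi$\\ \hline
$-34$&70&4&0.03534&&$-0.9895$&0\\
$-33$&60&1&0.00794&1.037&$-0.9776$&$-0.05$\\
$-31$&50&1&0.00802&1.075&$-0.9610$&$-0.18$\\
$-29$&38&1&0.01143&1.141&$-0.9345$&$-0.30$\\
$-27$&25&1&0.01340&1.257&$-0.8969$&$-0.47$\\
$-23$&11&1&0.01633&1.477&$-0.8425$&$-1.38$\\
$-18$&0&1&0.01141&1.847&$-0.7842$&$-2.26$\\
$-11$&$-10$&0&0.01132&2.286&$-0.7142$&3.19\\
0&$-16$&0&0.01149&2.408&$-0.6392$&4.26\\
12&$-19$&0&0.01066&2.013&$-0.5728$&4.19\\
27&$-17$&1&0.01610&1.599&$-0.5000$&5.17\\
45&$-12$&1&0.02531&1.318&$-0.4160$&6.73\\
67&0&2&0.04851&1.192&$-0.3020$&9.83\\
90&14&2&0.05563&1.283&$-0.1710$&$-10.07$\\
106&20&1&0.02085&1.550&$-0.0810$&$-5.64$\\
120&22&0&0.01331&1.762&$0$&$-4.48$
\end{tabular}
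\end{table}

\begin{table}[ht]
\caption{Path III. The sum of the angles $\theta$ is $33\dg$.}\label{tab3}
\begin{tabular}{rrr|rrr|r}
$\lambda$&$\beta$&$\theta$&$\ell^2\leq$&$M\leq$&$v$&$\varphi$\\ \hline
$-49$&70&7&0.04539&&$-0.9876$&0\\
$-48$&55&3&0.01990&1.040&$-0.9667$&$-0.05$\\
$-47$&40&2&0.01839&1.086&$-0.9377$&$-0.13$\\
$-45$&20&2&0.03191&1.158&$-0.8863$&$-0.49$\\
$-41$&0&2&0.03286&1.248&$-0.8205$&$-1.65$\\
$-35$&$-20$&2&0.03432&1.299&$-0.7430$&2.47\\
$-24$&$-40$&2&0.03845&1.249&$-0.6570$&2.70\\
5&$-58$&3&0.05352&1.135&$-0.5550$&3.32\\
65&$-60$&3&0.07083&1.053&$-0.4350$&3.67\\
110&$-43$&3&0.08013&1.102&$-0.2950$&4.35\\
127&$-25$&2&0.04070&1.378&$-0.1780$&3.66\\
133&$-12$&1&0.01563&1.849&$-0.0920$&2.04\\
135&0&1&0.01158&2.297&$0$&0.89
\end{tabular}
\end{table}

Hence the three paths are admissible. Since \eqref{first} and \eqref{step} persist when $\ell$ decreases, they remain admissible if all the angles $\theta$ are multiplied by the same number in $[-1,1]$.

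\subsection{Counting the linked lifts}

\begin{proposition}\label{proplink}
The following hold.
\begin{itemize}
\item[(i)] If $c^+\neq c^-$ have the same orientation, there are at least two linked lifts in the cell $\emptyset$, and at least three in each of the cells $\{1,2\}$, $\{2,3\}$, $\{1,3\}$.
\item[(ii)] If they have opposite orientations, there are four linked lifts in the cell $\{1,2,3\}$, and at least two in each cell $\{j\}$. There are at least three in $\{j\}$ if $|\phi_j|\geq110\dg$, where $\phi_j=\arg(c_j^+/c_j^-)\in(-180\dg,180\dg]$.
\end{itemize}
In both cases, there are at least $11$ linked lifts.
\end{proposition}

\begin{proof}
All angles are in degrees. We first give names to the lifts. Starting from $c^-$, follow the horizontal path whose shape runs from pole to pole along the meridians through the midpoints of $E_{j_1},\dots,E_{j_n}$, and then rotate by $\Phi$. We denote by $[j_1\dots j_n;\Phi]$ the endpoint of the lift starting at $\tilde c^-$. Two consecutive equal letters cancel. Since $\Pi$ is homogeneous of degree $4$, the angle $\Phi$ is defined modulo $1440$, and adding multiples of $360$ gives the four lifts of a configuration in a cell.

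Consider any path in $\Sp^*$ from $c^-$ to an equilateral configuration, which crosses $E_{j_1},\dots,E_{j_n}$ in this order. Its lift ends at $[j_1\dots j_n;\Phi]$, where $\Phi$ is the sum of:
\begin{itemize}
\item the increments of $\arg\zeta$ on the northern portions, and of $\arg\eta$ on the southern ones;
\item for each crossing, its longitude measured from the midpoint of its arc, with the sign $+$ for a crossing towards the south and $-$ otherwise.
\end{itemize}
Indeed, we can deform the path, with fixed endpoints, into one of the previous kind. During the deformation, $\Phi$ is continuous and constant modulo $360$.

A lifted path reaching a binary collision can leave it into any of the four adjacent cells. To compute its endpoint, we go around the collision on a small circle. According to the choice, this contributes nothing, or a single letter with the angle $\pm60$, or two letters. For a single letter, both signs are available, by choosing the end of the arc at which the collision occurs. For two letters, coming from the north, the two ways around give $(j,j+1)$ with the angle $120$ and $(j+1,j)$ with the angle $-120$; from the south the signs are reversed. The two ways lead to the same point, and so:
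\begin{equation}\label{rule}
\parbox{0.85\textwidth}{the letters $(j,j+1)$ in the positions $m,m+1$ can be replaced by $(j+1,j)$, provided that $(-1)^m\,240$ is added to $\Phi$.}
\end{equation}
By symmetry, the set of linked symbols is invariant under the cyclic shift of the letters, and under $(j,\Phi)\mapsto(-j,-\Phi)$. We write $\langle\psi\rangle=[12;\psi+120]$. By \eqref{rule}, the second symmetry sends $\langle\psi\rangle$ to $\langle-\psi\rangle$.

We now apply Lemma \ref{lemadm} four times.

\emph{Rotations.} On a rotation of $c^-$ we have $u=1$, and $v=-\cos(\varepsilon+s/2)$ solves \eqref{odev}. So $[\emptyset;\Phi]$ is linked for $|\Phi|<360$.

\emph{Path I.} By symmetry, Path I can start at either pole, visit any collision, and end at either pole. Two such paths, with all the angles $\theta$ replaced by $0$, lead to each of the points
$$
[12;0]=\langle-120\rangle,\qquad [13\,32;-240]=\langle-360\rangle,\qquad [1;60],
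$$
$$
[12\,2;180]=[1;180],\qquad [12\,3;120\pm60],\qquad [1\,23;-120\pm60].
$$
The rotations allow us to add any angle in $[-120,120]$. Using the symmetries, we find that $\langle\psi\rangle$ is linked for $|\psi|\leq480$, and that $[j;\Phi]$ and $[123;\Phi]$ are linked for $|\Phi|\leq300$. Now \eqref{rule} gives $[231;\Phi]=[123;\Phi+480]$ and $[312;\Phi]=[123;\Phi+960]$. Hence $[123;\Phi]$ is linked for every $\Phi$.

\emph{Path II.} The Hermitian product of the endpoints of a horizontal step is positive. So the step contributes to $\Phi$ the angle
$$
\varphi=\mp\arg\Big(1+\tan\big(45-\tfrac{|\beta|}2\big)\tan\big(45-\tfrac{|\beta'|}2\big)\,e^{i(\lambda'-\lambda)}\Big),
$$
with the sign $-$ in the northern hemisphere. These angles are listed in the tables, with an error less than $0.01$ each. For Path II their sum is $8.54\pm0.15$, and the crossings of $E_1$ and $E_2$ contribute $42$ and $-7$.

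As second half we take a path whose shape is the mirror image under $\lambda\mapsto240-\lambda$. Run backwards, it crosses $E_3$ and $E_1$, with the same contributions. We reach $[1231;\Phi]$ with $\Phi=87.08\pm0.3$, and the rotations add any angle in $[-34,34]$. So $[1231;\Phi]$ is linked for $60\leq\Phi\leq120$. By \eqref{rule},
$$
[1231;\Phi]=[1213;\Phi-240]=[23;\Phi-480].
$$
Using the symmetries, $\langle\psi\rangle$ is linked for $480\leq|\psi|\leq540$.

\emph{Path III.} The sum of the angles $\varphi$ is $20.78\pm0.12$, and the crossing of $E_1$ contributes $19$. As second half we take a path whose shape is the mirror image in the equator; it gives the same contributions. At the junction, $E_3$ is crossed towards the north, which contributes $45$. We reach $[131;\Phi]=[3;\Phi+240]$ with $\Phi=124.56\pm0.24$, and the rotations add any angle in $[-66,66]$. So $[j;\Phi]$ is linked for $300\leq|\Phi|\leq430$.

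In case (i), the lifts of $c^+$ in the cell $\emptyset$ have $\Phi\not\equiv0$ modulo $360$, so two of them satisfy $|\Phi|<360$. In each of the other three cells, the linked symbols cover a closed interval of length $1080$, which contains at least three lifts.

In case (ii), $[j;\Phi]$ is a lift of $c^+$ exactly when $\Phi\equiv\phi_j+180$ modulo $360$. The interval $|\Phi|\leq430$ contains two such values, and a third one if $540-|\phi_j|\leq430$. Finally, the angles $\phi_j$ differ by $120$ modulo $360$, so one of them satisfies $|\phi_j|\geq120$.
\end{proof}

\subsection{Comparing the two counts}

\begin{proposition}\label{propchoice}
Let $c^+\neq c^-$. If $b\notin\mathcal E(a)$, or if $a$ satisfies \eqref{neareq}, then some lift of $B$ is linked and not near.
\end{proposition}

\begin{proof}
Suppose that every linked lift is near. Then there are at least $11$ near lifts, and Proposition \ref{propnear} provides $j,k,l$ and two full cells. If $c^\pm$ have the same orientation, we find at least $4+4+3+2=13$ near lifts, which is impossible.

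So the orientations are opposite; by our choice of $\gamma^-$, the triangle $a$ is not collinear. The full cells cannot be $\{k\}$ and $\{l\}$, as this would give $14$ near lifts. Hence they are $\{j\}$ and $\{1,2,3\}$, there are exactly $12$ near lifts, and $b\in\mathcal E(a)$. Moreover, the cells $\{k\}$ and $\{l\}$ contain only two linked lifts each. Thus $|\phi_k|,|\phi_l|<110\dg$, which forces
\begin{equation}\label{large}
|\phi_j|>130\dg .
\end{equation}

It remains to exclude this under \eqref{neareq}. By \eqref{sides}, the spread of the numbers $r_m(A)^2$ is at least $\frac32\cos\beta_A$, while \eqref{neareq} bounds it by $0.1025$. So $\cos\beta_A\leq0.069$, and
$$
r_j(A)^2=1-\delta,\qquad |A_j|^2=(1+\delta)/3,\qquad |\delta|\leq0.069 .
$$
Condition $(T_{jj})$ reads $|A_j+B_j|>r_j(A)+r_j(B)$. Since $|B_j|^2\leq2/3$, it gives $r_j(B)<0.45$, whence $|B_j|>0.77$. It also gives $2A_j\cdot B_j>-\frac43\delta\geq-0.092$. As $|A_j|>0.557$, the angle between $A_j$ and $B_j$ is less than $97\dg$. By Lemma \ref{lemray}, $|\phi_j|<2.1\dg+97\dg+30\dg$, against \eqref{large}.
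\end{proof}

\section{Entire hyperbolic solutions}\label{sez4}

In the first three subsections we fix a linked lift $\tilde B$ such that
\begin{equation}\label{far}
\angle(\tilde A,\tilde B)>\pi .
\end{equation}
Let $P_R^\pm$ be the points of norm $R$ on the corresponding lifts of $\gamma^\pm$, and let $x_R$ be a minimizer from $P_R^-$ to $P_R^+$. We are going to let $R\to+\infty$.

\subsection{A level estimate}\label{sub41}
Since $U(x)\geq3/|x|$, we have $d(P_\varepsilon^\pm,0)\geq2\sqrt{6\varepsilon}$. As $\varepsilon\to0$, the directions of $P_\varepsilon^\pm$ tend to $\tilde c^\pm$. Rescaling a path from $\tilde c^-$ to $\tilde c^+$, and using $\sqrt{1+2U}\leq1+\sqrt{2U}$, we find
$$
d(P_\varepsilon^-,P_\varepsilon^+)\leq\sqrt\varepsilon\,\big(d_0(\tilde c^-,\tilde c^+)+o(1)\big).
$$
Since $\tilde B$ is linked, a small fixed $\varepsilon$ provides a shortcut between the two rays. The rays are minimizers, so there is $\kappa>0$ such that
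$$
d(P_R^-,P_R^+)\leq d(P_R^-,0)+d(P_R^+,0)-2\kappa,\qquad\text{for every }R\geq\varepsilon .
$$
By the triangle inequality, $d(x_R(t),0)\geq\kappa$ for all $t$. Therefore the paths $x_R$ avoid a fixed neighbourhood of the triple collision, and Lemma \ref{lemreg} applies to them.

\subsection{The virial identity and the asymptotic directions}\label{sub42}
The virial identity
$$
\frac{d^2}{dt^2}\Big(\frac12|x_R|^2\Big)=1+U(x_R)
$$
shows that $|x_R|^2$ is strictly convex; notice that its derivative is continuous at binary collisions.

By \eqref{far}, we can choose closed collision-free balls $D^-,D^+$ in $\Pi^{-1}(\Sp)$, centred at $\tilde A,\tilde B$, on which $\Pi$ is injective and whose mutual distance is larger than $\pi$. Let $K^\pm$ be the cones over them. On $K^\pm$ we have $|\nabla U|\leq C/|x|^2$.

We claim that, for every $\delta>0$ and all $\rho$ large enough, a minimizer from a point of norm $\rho$ in $K^-$ to a point of norm $\rho$ in $K^+$ satisfies
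\begin{equation}\label{radial}
\big|\dot x\mp x/|x|\big|\leq\delta\qquad\text{at its endpoint in }K^\pm .
\end{equation}
Indeed, comparison with the radial path bounds its Euclidean length by $2\rho+o(\rho)$. Rescale by $1/\rho$. By \eqref{cone}, every uniform limit as $\rho\to+\infty$ consists of two radii. So, for a time of order $\rho$ next to each endpoint, the force is $O(\rho^{-2})$ and the velocity is constant up to $o(1)$. It must then be radial and of norm $1$ up to $o(1)$, which proves the claim.

Fix a small $\delta$, and then a large $\rho_*$. Consider the set of all $\rho\in[\rho_*,R]$ with the following property: for every $r\in[\rho,R]$, there are two times $t_r^-<t_r^+$ at which $|x_R|=r$, and $x_R(t_r^\pm)\in K^\pm$. This set is closed, and contains $R$ when $R$ is large. For $\rho$ in this set, \eqref{radial} applies at all the times $t_r^\pm$, so the radial speed is at least $1/2$ there. Integrating the equation, we get
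\begin{equation}\label{tail}
|\dot x_R(t_\rho^\pm)-\dot x_R(t_R^\pm)|\leq 2C/\rho .
\end{equation}
By \eqref{radial} again, the direction of $x_R(t_\rho^\pm)$ differs from that of $P_R^\pm$ by at most $2\delta+2C/\rho_*$. It is therefore interior to $D^\pm$, and the set is also open. In conclusion, for $R$ large the above property and \eqref{tail} hold for all $\rho\in[\rho_*,R]$. Finally, the claim also gives $\dot x_R(t_R^-)\to a$ and $\dot x_R(t_R^+)\to b$.

\subsection{Passing to the limit: a regularized solution}\label{sub43}
The arc of $x_R$ in $\{|x|\leq\rho_*\}$ is a minimizer with endpoints in a fixed compact set, so its length is bounded. The two remaining arcs are solutions in $K^\pm$, with radial speed at least $1/2$. By Ascoli's theorem and the continuous dependence on initial data, a subsequence converges locally uniformly to a path going to infinity in $K^-$ and in $K^+$.

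This path is a minimizer, because $L$ is lower semicontinuous and $d$ is continuous at collision-free points. It avoids $0$ by Subsection \ref{sub41}. By Lemma \ref{lemreg}, it is an entire solution $x$, with at most finitely many regularized binary collisions. Passing to the limit in \eqref{tail}, we obtain
$$
\dot x(-\infty)=a,\qquad\dot x(+\infty)=b,
$$
and the direction of $x$ in $\widetilde X$ tends to $\tilde A$ as $t\to-\infty$.

\subsection{Avoiding collisions}\label{sub44}
We now keep $\tilde A$ fixed and let $b$ vary. Continue the solutions of the beam of $a$ through binary collisions by the Levi-Civita equations, and lift them so that they come from the direction $\tilde A$. By (F1), those which avoid $0$ and are hyperbolic in the future form an analytic three-dimensional manifold $\mathcal B$, on which the outgoing velocity is analytic. Let $\mathcal C\subset\mathcal B$ be the closed subset of the minimizers having a collision. We show that $\mathcal C$ is a null set; then so is the set of its outgoing velocities.

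First, two minimizers $x,\hat x\in\mathcal B$ with a common point $x(t_0)=\hat x(t_1)$ in $\widetilde X$ coincide (compare with \cite{MV2}). Indeed, shift the time as in (F1). The path
$$
t\mapsto x(t)+(2+t/T)\big(\hat x(-T)-x(-T)\big),\qquad -2T\leq t\leq-T,
$$
joins $x(-2T)$ to $\hat x(-T)$. As $T\to+\infty$, its length is $L(x|_{[-2T,-T]})+o(1)$, because $\hat x-x$ tends to a vector orthogonal to $a$. The minimality of $x$ gives
$$
L(x|_{[-T,t_0]})\leq L(\hat x|_{[-T,t_1]})+o(1),
$$
and the opposite inequality follows by symmetry. So the path above, followed by $\hat x|_{[-T,t_1]}$ and $x|_{[t_0,t_0+1]}$, is minimizing up to $o(1)$. Its fixed portion, made of $\hat x|_{[t_1-1,t_1]}$ and $x|_{[t_0,t_0+1]}$, is then a minimizer. By Lemma \ref{lemreg}, $x$ and $\hat x$ coincide up to a time shift.

Now let $x\in\mathcal C$. Solutions close to $x$ in $\mathcal B$ can collide only near the finitely many collisions of $x$. Near each of these, in the coordinates of Lemma \ref{lemreg}, they cross the hypersurface $\mathrm{Re}(\bar zz')=0$ once and transversally. The value of $y$ at the crossing defines an analytic map $Y$ from a connected neighbourhood of $x$ in $\mathcal B$ to $\R^2$.

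By the previous paragraph, $Y$ is injective on the closed set of the minimizers which collide at this crossing. Outside a null set, $Y$ has constant rank, so it is locally a projection with fibres of positive dimension. By Fubini's theorem, that closed set has measure zero. Hence $\mathcal C$ is a null set.

\subsection{Conclusion}
We prove Theorems \ref{thmain} and \ref{thall} together. Fix $a\in\Sp^*$. We discard three null sets of outgoing velocities $b$:
\begin{itemize}
\item the collinear ones;
\item those of the solutions in $\mathcal C$;
\item those for which $\angle(\tilde A,\tilde B)=\pi$ for some lift $\tilde B$.
\end{itemize}
The last set is null because a distance function has gradient of norm $1$ almost everywhere, while the gradient vanishes almost everywhere on a level set. By $G$-invariance, none of these sets depends on the lift $\tilde A$.

On each remaining circle $\{e^{i\theta}b\}$, we choose the rays $\gamma^+$ by rotating one of them. Then $c^+=c^-$ for at most one point of the circle. Let $b$ be any other point which has not been discarded, and assume that $b\notin\mathcal E(a)$ or that \eqref{neareq} holds. Proposition \ref{propchoice} gives a linked lift satisfying \eqref{far}. Subsection \ref{sub43} gives an entire minimizer with limit velocities $a$ and $b$. It does not belong to $\mathcal C$, so it is collision-free, and $b\in\mathcal I(a)$.

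The set $\mathcal I(a)$ is $\sigma$-compact by (F1), hence measurable. By Fubini's theorem, the one point left out on each circle is irrelevant. This proves Theorem \ref{thall}, and Theorem \ref{thmain} under assumption \eqref{neareq}. If $a$ is collinear, then $\mathcal E(a)=\emptyset$, and Theorem \ref{thmain} follows from Theorem \ref{thall}.\qed

\begin{remark}
By Sard's theorem, almost every point of $\mathcal I(a)$ is a regular value of the scattering map, hence an interior point. So in Theorem \ref{thmain} the image contains an open and dense subset of $\Sp$.
\end{remark}

\begin{remark}\label{remgap}
The proof of Proposition \ref{propchoice} isolates the only situation which we cannot treat: the orientations are opposite, twelve lifts are near, and \eqref{large} holds. In this case the linked lifts that we have found may all be near, and minimization in their classes gives no information. Whether every beam of three equal masses has a dense image remains open.
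\end{remark}

\end{document}
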